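\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym,indentfirst}

\newtheorem{prop}{Proposition}[section]
\newtheorem{rema}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bil}[2]{[\![#1,#2]\!]}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\fim}{\hfill$\blacksquare$\medskip}

\title{Global solutions to the generalized Boussinesq equation at every subcritical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

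\begin{document}
\maketitle

\begin{abstract}
For every integer $k\ge2$, the defocusing Boussinesq equation
$u_{tt}-u_{xx}+u_{xxxx}-(|u|^{2k}u)_{xx}=0$ is shown to be globally well-posed for data of any size in $H^s(\R)$ whenever $s$ exceeds the scaling exponent $1/2-1/k$. The Sobolev norms grow more slowly than any power of time. Below this exponent the problem is ill-posed. The same proof gives the full subcritical range for the defocusing generalized KdV and Schr\"odinger equations on the line, with scattering for the latter.
\end{abstract}

\section{Introduction}

This paper concerns the initial value problem (IVP)
\begin{equation}\label{NLB}
\left\{
\begin{array}{l}
u_{tt}-u_{xx}+u_{xxxx}-(|u|^{2k}u)_{xx}=0,\quad x\in\R,\ t>0,\\
u(x,0)=\phi(x),\quad \partial_tu(x,0)=\psi_x(x),
\end{array}\right.
\end{equation}
where $u$ is real valued and $k$ is a positive integer. The model with a quadratic nonlinearity goes back to the work of Boussinesq on long water waves. If we write $u_t=v_x$ with $v(0)=\psi$, then smooth solutions preserve the energy
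\begin{equation}\label{EC}
E=\frac12\|u\|_{H^1}^2+\frac12\|v\|_{L^2}^2+\frac1{2k+2}\|u\|_{L^{2k+2}}^{2k+2}.
\end{equation}
Hence the local solutions constructed by Linares \cite{L} in $H^1\times L^2$ are global.

The term $u_{xx}$ is of lower order at high frequencies. The rest of the equation has a scaling symmetry, with critical exponent
\[
s_k=\frac12-\frac1k .
\]
For $k\ge2$, local solutions exist in $H^s\times H^{s-1}$ for every $s>s_k$ (Farah \cite{F}). The question is whether they are global when the energy is infinite. Farah and Linares \cite{FL} began the study of this question. They treated the cubic equation for $s>2/3$, using the $I$-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Farah and Wang \cite{FW} then obtained $s>1-\frac1{3k}$ for all $k$, which to our knowledge is still the best result for $k\ge2$. Our main theorem removes the gap between the local and the global subcritical theory.

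\begin{theo}\label{T1}
Let $k\ge2$ and $s>s_k$. Then the IVP \eqref{NLB} is globally well-posed in $H^s(\R)\times H^{s-1}(\R)$. For every $T>0$,
\begin{equation}\label{pb}
\sup_{t\in[0,T]}\left\{\|u(t)\|_{H^s}+\|v(t)\|_{H^{s-1}}\right\}\le C\exp\left(C\sqrt{\log(2+T)}\right),
\end{equation}
with $C$ determined by $k$, $s$ and the norm of the data.
\end{theo}

For the quintic equation, the condition $s>5/6$ becomes $s>0$. Apart from the endpoint, the range cannot be enlarged.

\begin{theo}\label{T2}
Let $k\ge2$ and $s<s_k$. There are Schwartz data tending to zero in $H^s\times H^{s-1}$, and times $t_n\to0$, for which the solutions of \eqref{NLB} satisfy $\|v_n(t_n)\|_{H^{s-1}}\to\infty$.
\end{theo}

Equation \eqref{NLB} has no conserved mass, and no gauge or Galilean symmetry. Our proof uses none of these, and it also applies to
\begin{align}
&u_t+u_{xxx}=(u^{2k+1})_x, && u:\R\times\R\to\R,\tag{KdV}\label{KdV}\\
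&iu_t+u_{xx}=|u|^{2k}u, && u:\R\times\R\to\mathbb{C}.\tag{NLS}\label{NLS}
\end{align}
Both equations have the critical exponent $s_k$. For $k=2$ the critical norm is conserved, and Dodson \cite{D1,D2} proved global well-posedness and scattering in $L^2$. For $k\ge3$, Farah, Linares and Pastor \cite{FLP} obtained global solutions of \eqref{KdV} when $s>\frac45-\frac2{5k}$. Global existence and scattering for \eqref{NLS} below $H^1$, in a range of $s$ that stays away from $s_k$, are due to Colliander, Holmer, Visan and Zhang \cite{CHVZ}; see also \cite{MZ}.

\begin{theo}\label{T3}
Let $k\ge3$ and $s>s_k$. Then \eqref{KdV} and \eqref{NLS} are globally well-posed in $H^s(\R)$. Every such solution of \eqref{NLS} scatters, that is, $e^{-it\partial_x^2}u(t)$ converges in $H^s$ as $t\to\pm\infty$.
\end{theo}

\begin{rema}
We do not reach the endpoint $s=s_k$. The argument also excludes the cubic power, because it uses the inequality $2k-1\ge k+1$.
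\end{rema}

In \cite{FL,FW,FLP}, the increment of a modified energy is estimated on each interval of local existence, and the increments are added. We estimate it on all of $[0,T]$ at once. A wave of frequency $\mu$ crosses the part of the solution with frequencies below $\lambda\ll\mu$ only once. This bounds the space-time integral of its mass density against the low frequency \emph{energy density}, potential energy included. The errors caused by the frequency truncations are controlled by integrals of the same kind, with a small factor. Iterating this inequality, we control the energy below frequency $N$ up to times of order $\exp(c\log^2N)$.

The main difficulty is that the low frequencies act on the high ones through the potential $|u|^{2k}$, which the energy density does not dominate in a scale invariant way. It does dominate the derivative of this potential when $k\ge2$. We therefore rewrite all the errors so that only such derivatives, or transversal interactions, remain.

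Several ingredients come from earlier work. Long time estimates proved by induction on the frequency were introduced by Dodson, who also combined them with the $I$-method for radial data \cite{D1,D3}. Frequency localized density-flux identities, the division of their error symbols, and the resulting bilinear estimates uniform in translations follow the small data theory of Ifrim and Tataru for cubic equations \cite{IT1,IT4}; see also \cite{IMT}. The underlying interaction functional is that of \cite{PV,CGT}, and mass was played against energy for \eqref{KdV} by Tao \cite{T2}. Very recently, the full subcritical range was reached for defocusing Schr\"odinger equations in higher dimensions: by Su and Zhao \cite{SZ} for the cubic equation on $\R^3$, and in \cite{R2} on $\R^2$. See also \cite{W} for mass-critical equations and systems. We do not use these results.

Section 2 introduces the modified energy, and Section 3 the space-time quantities that control it. Section 4 contains the local theory and the proof of Theorem \ref{T2}. The almost conservation laws are derived in Section 5 and turned into bilinear estimates in Section 6. Theorems \ref{T1} and \ref{T3} are proved in Section 7.

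\section{Modified energy functional}

From now on $k\ge2$, $p=2k+1$, $f(u)=|u|^{2k}u$, $F(u)=|u|^{p+1}/(p+1)$ and $D=-i\partial_x$. In order to rescale, we embed \eqref{NLB} in the family
\begin{equation}\tag{B}\label{B}
u_t=v_x,\qquad v_t=(m^2u-u_{xx}+f(u))_x,\qquad 0<m\le1 .
\end{equation}
For \eqref{NLS} and \eqref{KdV} we agree that $m=0$ and $v=0$. All three equations take the form
\begin{equation}\label{Z}
iz_t=\omega(D)z+\beta(D)f(u),\qquad u=\pi z,
\end{equation}
according to the following table, where $\ell(\xi)=\sqrt{m^2+\xi^2}$.
\[
\begin{array}{l|ccccc}
 & z&\pi z&\omega&\beta&\alpha\\ \hline
\eqref{B}& u-\sgn(D)\ell(D)^{-1}v&\re z&|\xi|\ell&|\xi|/\ell&2\\
\eqref{NLS}&u&z&\xi^2&1&2\\
\eqref{KdV}&2\cdot\mathbf 1_{\{D<0\}}u&\re z&|\xi|^3&2|\xi|\mathbf 1_{\{\xi<0\}}&3
\end{array}
\]
On compact subsets of $\R\setminus\{0\}$ the symbols $\omega$ and $\beta$ are smooth, and $\omega$, $\xi\omega'$, $\omega''$ are positive, with bounds uniform in $m$. For \eqref{B} we have $v=-\sgn(D)\ell(D)(z-\pi z)$. If $m=1$, then $\|z\|_{H^s}^2=\|u\|_{H^s}^2+\|v\|_{H^{s-1}}^2$.

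The transformation
\begin{equation}\label{scal}
z\mapsto\lambda^{-1/k}z(x/\lambda,t/\lambda^\alpha),\qquad m\mapsto m/\lambda,
\end{equation}
maps solutions to solutions and sends the frequency $\lambda$ to $1$.

Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic $\lambda$ put $P_{\le\lambda}=\chi(D/\lambda)$, $w_{\le\lambda}=P_{\le\lambda}w$ and $w_\lambda=w_{\le\lambda}-w_{\le\lambda/2}$. With $a=u_{\le\lambda}$ and $b=v_{\le\lambda}$, the modified energy is
\[
E_\lambda(t)=\int e_\lambda\,dx,\qquad e_\lambda=\tfrac12\left(|a_x|^2+m^2|a|^2+b^2\right)+F(a).
\]
Note that $e_\lambda$ is comparable to $|g_\lambda|^2$, where
\[
g_\lambda=(a_x,\ |a|^{k+1},\ ma,\ b).
\]

The truncated solution solves the same equation with $f(a)+\cC$ in place of $f(a)$, where
\[
\cC=P_{\le\lambda}f(u)-f(a).
\]
Put $G=m^2a-a_{xx}+f(a)$. Differentiating $e_\lambda$, we find
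\begin{equation}\label{EL}
\partial_te_\lambda+\partial_xj_\lambda=\Sigma,
\end{equation}
with
\[
\begin{array}{l|ll}
&j_\lambda&\Sigma\\ \hline
\eqref{B}&-bG-a_xb_x& b\,\cC_x\\
\eqref{NLS}&-\im(\bar a_xG)&\im(\bar a_x\cC_x+\overline{f(a)}\,\cC)\\
\eqref{KdV}&-a_xG_x-\frac12G^2&a_x\cC_{xx}+f(a)\cC_x .
\end{array}
\]

We also need frequency localized mass densities. Normalize the Fourier transform by $w=\int e^{ix\xi}\hat w\,d\xi$. Let $J$ be one of the intervals $\pm[\frac14,4]$. For a smooth function $\varphi$ supported in $J\times J$, set
\[
\rho_\varphi(w,w')=\iint\varphi(\xi,\xi')\,\hat w(\xi)\overline{\widehat{w'}(\xi')}\,e^{ix(\xi-\xi')}\,d\xi\,d\xi',\qquad\rho_\varphi=\rho_\varphi(z,z).
\]
With $\Omega(\xi,\xi')=\frac{\omega(\xi)-\omega(\xi')}{\xi-\xi'}$, equation \eqref{Z} gives
\begin{equation}\label{ML}
\partial_t\rho_\varphi+\partial_x\rho_{\varphi\Omega}=-i\rho_\varphi(\beta(D)f(u),z)+i\rho_\varphi(z,\beta(D)f(u)).
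\end{equation}

\section{Notations and preliminary results}

We write $X\lesssim Y$ for $X\le CY$. In Sections 3, 5 and 6 the constants are independent of the solution and of the parameters $T$, $m$, $\eps$, $\lambda_0$. The norm of $L^r(\R\times[0,T])$ is denoted by $\|\cdot\|_r$, and $\iint$ without variables is the integral over this strip. We set $\tau_hw=w(\cdot+h)$ and
\[
\bil{w}{w'}=\sup_{h\in\R}\big\|\,|w|\,|\tau_hw'|\,\big\|_2 .
\]

As in \cite{T1}, $\cL(w_1,\dots,w_n)$ denotes a finite sum of expressions
\[
\int\tau_{y_1}w_1\cdots\tau_{y_n}w_n\,d\mathfrak m(y),
\]
where the measure $\mathfrak m$ does not depend on time and has total variation $O(1)$. Factors may be conjugated, and a vector stands for any of its components. In upper bounds the measure is positive. A multilinear multiplier with a smooth compactly supported symbol has this form, with a bound involving finitely many derivatives of the symbol. By Minkowski's inequality, an estimate for products that is uniform in the translations passes to $\cL$.

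Since $P_{\le\lambda}=P_{\le\lambda}P_{\le\lambda'}$ for $\lambda<\lambda'$, Jensen's inequality gives
\begin{equation}\label{mono}
|g_\lambda|\le\cL(|g_{\lambda'}|),\qquad E_\lambda\lesssim E_{\lambda'}\qquad(\lambda\le\lambda').
\end{equation}
Integrating $\partial_x|w|^3$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{GN}
\|w\|_{L^\infty_x}^6\lesssim\|w\|_{L^2_x}^2\,\|\partial_x|w|^2\|_{L^2_x}^2 .
\end{equation}

A solution is called \emph{smooth} if $z\in C([0,T];H^r)$ for all $r$. In Sections 3, 5 and 6 we consider a smooth solution such that, for some $0<\eps\le1$ and some dyadic $\lambda_0\ge m$,
\begin{equation}\tag{H}\label{H}
E_\lambda(t)\le\eps^2\lambda^{2(1-s_k)}\qquad\text{for all }\lambda\ge\lambda_0,\ t\in[0,T].
\end{equation}

Our constants are dyadic and are chosen in the following order. First comes $C_0\ge8$, which depends only on $k$ and is determined in the proof of Proposition \ref{P6}. Next we choose
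\[
c_0\le\frac1{8p},\qquad\kappa\le\frac{c_0}{16pC_0},\qquad K=4C_0 .
\]
A dyadic frequency is called \emph{fixed} if it is determined by these constants. Only finitely many fixed frequencies occur in the proofs, and the last constant $C_1$ is larger than all their reciprocals.

\begin{defi}
For $\lambda\ge\lambda_0$, let $M_\lambda=\lambda^{s_k}\|z_\lambda\|_{L^\infty_tL^2_x}$ and
\[
B_\lambda=\sup_{\mu\ge C_0\lambda}\lambda^{s_k-1}\mu^{s_k+\frac{\alpha-1}2}\bil{g_\lambda}{z_\mu}
+\max_{\lambda\le\mu\le C_0\lambda}\lambda^{2s_k+\frac{\alpha-3}2}\sup_h\|\partial_x(z_\lambda\overline{\tau_hz_\mu})\|_2 .
\]
For $\lambda\ge C_1\lambda_0$, let
\[
\cM_\lambda=\sup_{\nu\ge\lambda/C_1}M_\nu,\qquad\cB_\lambda=\sum_{\nu\ge\lambda/C_1}B_\nu .
\]
\end{defi}

For a smooth solution, $M_\lambda$ and $B_\lambda$ are finite and decay faster than any power of $\lambda$. These quantities and the hypothesis \eqref{H} are invariant under \eqref{scal}, once all frequencies are divided by the scaling factor. So any $\lambda\ge C_1\lambda_0$ can be normalized to $1$. When $1\ge C_1\lambda_0$ we say that we work \emph{at unit scale}, and we write $\cM=\cM_1$, $\cB=\cB_1$.

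Put $\theta=1/p$. For $\lambda\ge\lambda_0$ we have
\begin{equation}\label{fix}
z_\lambda=\lambda^{-1}\cL(g_{2\lambda}),\qquad\lambda^{-1/k}\|z_\lambda\|_\infty\lesssim M_\lambda\lesssim\eps,\qquad\|u_{\le\lambda}\|_\infty\lesssim\eps^\theta\lambda^{1/k}.
\end{equation}
The first relation follows from the definition of $z$. The second follows from the first, \eqref{H} and Bernstein's inequality. The third follows from $|a|^{k+2}\lesssim\int|a|^{k+1}|a_x|\,dx\lesssim E_\lambda$.

At unit scale, a \emph{band} is a sum of functions $z_\nu$ with $\nu$ fixed. A \emph{block} is either a band or a function $u_{\le\nu}$ with $\nu$ fixed. By \eqref{fix}, blocks are $O(\eps^\theta)$ and bands are $O(\eps)$ in $L^\infty$.

\begin{lemm}\label{L3}
At unit scale, let $\zeta$ be a band.
\begin{enumerate}
\item[(i)] We have $\|\zeta\|_8^8\lesssim\eps^4\cB^2$ and, for all $h$,
\[
\|\partial_x(\zeta\,\overline{\tau_h\zeta})\|_2+\|\zeta_x\,\tau_h\zeta-\zeta\,\tau_h\zeta_x\|_2\lesssim\cB .
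\]
\item[(ii)] If $w_1,\dots,w_n$ are blocks and $n\ge k+1$, then $\|\cL(\zeta,w_1,\dots,w_n)\|_2\lesssim\cB$.
\item[(iii)] Let $\lambda$ and $\Lambda\ge C_0\lambda$ be fixed, and let $\Pi$ be a multiplier with a smooth symbol supported in $|\xi|\le\Lambda/2$. Then, for all $h$,
\[
\iint|\tau_hg_\lambda|\,\big|\Pi[f(u)-f(u_{\le\Lambda})]\big|\lesssim\cB^2 .
\]
\end{enumerate}
\end{lemm}

\pf (i) Let $\nu\le\nu'$ be fixed. If $\nu'\le C_0\nu$, then $\|\partial_x(z_\nu\overline{\tau_hz_{\nu'}})\|_2\lesssim B_\nu$ by definition. Otherwise $\nu'\ge2C_0\nu$, and this expression is $\cL(g_{2\nu},z_{\nu'})$, with norm $O(B_{2\nu})$. This bounds $\partial_x(\zeta\overline{\tau_h\zeta})$. The bound for the Wronskian then follows from the identity
\[
|w_xw'-ww'_x|^2=|\partial_x(w\overline{w'})|^2-\partial_x|w|^2\,\partial_x|w'|^2 .
\]
The $L^8$ bound follows from \eqref{GN} and $\|\zeta\|_{L^\infty_tL^2_x}\lesssim\eps$.

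(ii) Blocks are bounded, so we may take $n=k+1$. Choose a fixed $\nu_0$ such that $C_0\nu_0$ is below all the dyadic frequencies that define $\zeta$ and the $w_i$. Every block $u_{\le\nu}$ equals $u_{\le\nu_0}+\pi\zeta'$ for some band $\zeta'$. By the arithmetic-geometric mean inequality, it suffices to observe that
\[
\bil{|u_{\le\nu_0}|^{k+1}}{\zeta}\lesssim B_{\nu_0},\qquad
\bil{|\zeta'|^{k+1}}{\zeta}\lesssim\|\zeta'\|_8^3\|\zeta\|_8\lesssim\cB .
\]
Note that (i) and (ii) use only the $B_\nu$ with $\nu$ fixed.

(iii) Write $f(u)-f(u_{\le\Lambda})=\sum_{\nu\ge2\Lambda}[f(u_{\le\nu})-f(u_{\le\nu/2})]$. Up to conjugations, each bracket is a sum of products of $u_\nu$ with $2k$ factors $u_{\le\nu}$ or $u_{\le\nu/2}$. Split each of these factors into $u_{\le c_0\nu/2}$ and the rest. The term containing $2k$ low parts has spectrum in $|\xi|\ge3\nu/8$, so $\Pi$ annihilates it.

The other terms have the form $u_\nu G_\nu$. After $\nu$ is normalized to $1$, the function $G_\nu$ is a sum of products of a band and $2k-1\ge k+1$ blocks. Thus (ii) and \eqref{scal} give
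\[
\|G_\nu\|_2\lesssim\nu^{\frac{3-\alpha}2}\sum_{\nu'\sim\nu}B_{\nu'},
\]
where $\nu'/\nu$ ranges over fixed frequencies. Moreover $\bil{g_\lambda}{u_\nu}\lesssim\nu^{-s_k-\frac{\alpha-1}2}B_\lambda$. Since $\alpha\ge2$ and $s_k\ge0$, the integral is at most a constant times
\[
B_\lambda\sum_{\nu\ge2\Lambda}\nu^{2-\alpha-s_k}\sum_{\nu'\sim\nu}B_{\nu'}\lesssim\cB^2 .
\]
\fim

\section{Local theory}

We include the short proof of the known local result, in order to fix the class of solutions. In this section $m=1$ for \eqref{B}.

\begin{prop}\label{P4}
Let $s>s_k$, and choose $q>2k$ with $\frac12-\frac2q<s$. For \eqref{B} and \eqref{NLS}, every $z(0)\in H^s$ generates a unique solution in
\[
X=C([0,T_0];H^s)\cap L^q([0,T_0];L^\infty),
\]
where $T_0>0$ depends only on a bound for $\|z(0)\|_{H^s}$. The solution map is Lipschitz on bounded sets, and higher regularity persists.
\end{prop}

\pf The Strichartz estimate in $L^q_tL^r_x$, with $\frac1r=\frac12-\frac2q$, and the embedding $W^{s,r}\subset L^\infty$ give $\|e^{it\partial_x^2}w\|_X\lesssim\|w\|_{H^s}$. Write \eqref{Z} as
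\[
iz_t+z_{xx}=(\omega(D)-D^2)z+\beta(D)f(\pi z).
\]
Both multipliers on the right are bounded on $H^s$. The product rule in $H^s\cap L^\infty$ gives
\[
\|f(\pi z)-f(\pi z')\|_{L^1_tH^s}\lesssim T_0^{1-2k/q}(\|z\|_X+\|z'\|_X)^{2k}\|z-z'\|_X .
\]
So Duhamel's formula defines a contraction for small $T_0$. Persistence of regularity follows from Gronwall's inequality and
\begin{equation}\label{tame}
\|f(u)\|_{H^r}\lesssim\|u\|_{L^\infty}^{2k}\|u\|_{H^r},\qquad r\ge0 .
\end{equation}
\fim

For \eqref{KdV} with $k\ge3$ we use the theorem of Kenig, Ponce and Vega \cite{KPV}; see also \cite[Theorem 1.1]{FLP}. It states that for $s>s_k$ the problem is locally well-posed in $H^s$, with uniqueness in an auxiliary space and existence time depending only on the $H^s$ norm, and that higher regularity persists. By the conservation laws, data in $\bigcap_rH^r$ therefore give global smooth solutions of all three equations.

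The next proof passes to a small dispersion limit, an idea used for other equations in \cite{CCT}. Earlier ill-posedness results for generalized Boussinesq equations can be found in \cite{GHK}.

\medskip
\noindent\textbf{Proof of Theorem \ref{T2}. } Fix a real Schwartz function $U_0\ne0$ with spectrum in $1\le|\xi|\le2$. Given $\eta>0$, let $\lambda$ be large and $A=\eta\lambda^{1/2-s}$. The data $(A\,U_0(\lambda x),0)$ have norm comparable to $\eta$. Moreover
\[
\hbar:=\lambda A^{-k}=\eta^{-k}\lambda^{k(s-s_k)}\to0\qquad\text{as }\lambda\to\infty .
\]
Put $u=AU$ and $v=A^{k+1}V$, in the variables $y=\lambda x$ and $r=\lambda A^kt$. Then
\[
U_r=V_y,\qquad V_r=\left(f(U)+\hbar^2\lambda^{-2}U-\hbar^2U_{yy}\right)_y .
\]
Conservation of energy gives $\int(\frac12V^2+F(U))\le\int F(U_0)+O(\hbar^2)$. In particular $V$ is bounded in $L^2$, so $\int f(U_0)(U-U_0)=O(r)$. By the uniform convexity of $F$,
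\[
\|U-U_0\|_{L^{p+1}}^{p+1}\lesssim\int\big(F(U)-F(U_0)-f(U_0)(U-U_0)\big)\,dy\lesssim\hbar^2+r .
\]
Choose a real function $\vartheta$ with $\hat\vartheta\in C_c^\infty(\R\setminus\{0\})$ and $\int f(U_0)\vartheta'=-1$. For $\hbar,r\le1$,
\[
\frac d{dr}\int V\vartheta\,dy=1+O\big((\hbar^2+r)^{1/(p+1)}\big).
\]
Hence $\int V(r_0)\vartheta\ge r_0/2$ for a fixed small $r_0$ and all small $\hbar$. At the time $t=r_0\lambda^{-1}A^{-k}$, duality gives
\[
\|v(t)\|_{H^{s-1}}\gtrsim A^{k+1}\lambda^{s-3/2}=\eta/\hbar .
\]
It remains to take $\eta=1/n$ and then $\lambda$ sufficiently large.
\fim

\section{Almost conservation law}

We work at unit scale and put
\[
a_0=u_{\le\kappa},\qquad b_0=v_{\le\kappa},\qquad\zeta=z_{\le K}-z_{\le\kappa}.
\]
Thus $u_{\le K}=a_0+\pi\zeta$. For a complex number $X$ we write $X^{(1)}=X$ and $X^{(-1)}=\bar X$.

\begin{defi}\label{mon}
A \emph{monomial} is an expression
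\[
\int\sigma(\eta,\xi)\prod_{i=1}^r\hat w_i(\eta_i)e^{ix\eta_i}\prod_{l=1}^n\big(\hat\zeta(\xi_l)e^{ix\xi_l}\big)^{(\iota_l)}\,d\eta\,d\xi
\]
with the following properties.
\begin{enumerate}
\item[(a)] $\iota_l=\pm1$, $n\ge1$ and $p+1\le r+n\le2p$.
\item[(b)] Each $w_i$ is $a_0$ or $\bar a_0$, except that $w_1$ may be $b_0$.
\item[(c)] The symbol $\sigma$ is smooth for $|\eta_i|<4\kappa$ and $\xi_l\ne0$, locally uniformly with respect to the parameters, and it vanishes when $\max_l|\xi_l|\le c_0$.
\end{enumerate}
A \emph{remainder} is a finite sum of monomials. It is \emph{quadratic} if all its monomials have $n\ge2$ and no factor $b_0$.
\end{defi}

A quadratic remainder satisfies
\begin{equation}\label{quad}
|R|\le\eps^\theta\cL(|\zeta|^2),\qquad\|R\|_{L^\infty_tL^1_x}\lesssim\eps^\theta\cM^2 .
\end{equation}

We say that a remainder \emph{vanishes on plane waves} if the following substitution always produces a periodic function of mean zero: $b_0$ is replaced by $0$, $a_0$ by a constant (real, except for \eqref{NLS}), and $\zeta$ by $Ae^{ix\xi}$ with $A\in\mathbb C$ and $\xi\ne0$.

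\begin{lemm}\label{L5}
If a remainder $\Sigma_0$ vanishes on plane waves, then
\[
\Sigma_0=\partial_tR+\partial_x\Phi+S,\qquad\|S\|_1\lesssim\cB^2,
\]
where $R$ is a quadratic remainder and $\Phi$ is a remainder. If $\Sigma_0$ is quadratic, so is $\Phi$.
\end{lemm}

\pf Call a term \emph{negligible} if its $L^1$ norm is $O(\cB^2)$.

\medskip\noindent\textbf{Step 1: $n=1$.} On the support of the symbol, $|\xi_1|\ge c_0$ and $|\sum\eta_i|\le8p\kappa\le c_0/2$. We may divide the symbol by the total frequency $\iota_1\xi_1+\sum\eta_i$. So the monomial is the $x$-derivative of a monomial. From now on $n\ge2$.

\medskip\noindent\textbf{Step 2: terms with an energy factor.} Consider an expression as in Definition \ref{mon} in which $w_1$ is $b_0$, $\partial_xa_0$ or $\partial_x\bar a_0$. We claim that it is negligible.

Split each $\zeta$ into $z_{\le c_0/2}-z_{\le\kappa}$ and $\zeta_{\rm hi}=\sum_{c_0\le\nu\le K}z_\nu$. By (c), every nonzero term contains a factor $\zeta_{\rm hi}$. Since $c_0\ge C_0\kappa$, we have $\bil{w_1}{\zeta_{\rm hi}}\lesssim B_\kappa$. The remaining factors consist of a band and at least $2k-1\ge k+1$ blocks. Lemma \ref{L3}(ii) and the Cauchy--Schwarz inequality prove the claim.

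\medskip\noindent\textbf{Step 3: freezing the low frequencies.} We are left with monomials without $b_0$. Taylor's formula gives
\[
\sigma(\eta,\xi)=\sigma(0,\xi)+\sum_i\eta_i\sigma_i(\eta,\xi),
\]
where the $\sigma_i$ satisfy (c). The terms in the sum are negligible by Step 2. What remains is a sum of expressions $Q\,\cT_\sigma$. Here $Q$ is a product of $r$ factors $a_0$ or $\bar a_0$, and $\cT_\sigma$ is an $n$-linear expression in $\zeta,\bar\zeta$ with a symbol $\sigma(\xi)$.

List the unconjugated factors first, and collect the terms with the same $Q$, the same $n$ and the same $d=\sum\iota_l$. (If $a_0$ is real we identify it with $\bar a_0$.) The terms already removed, and those with $d\ne0$, have mean zero on plane waves. The hypothesis therefore says that
\[
\sum_{d=0}Q(a_0)|A|^n\sigma(\xi,\dots,\xi)=0\qquad\text{for all constants }a_0,\ A.
\]
The functions $Q(a_0)|A|^n$ are linearly independent. Hence
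\begin{equation}\label{diag}
\sigma(\xi,\dots,\xi)=0\qquad\text{whenever }d=0 .
\end{equation}
After multiplying by cutoffs equal to $1$ on the spectrum of $\zeta$, we may assume that $\sigma\in C_c^\infty((\R\setminus\{0\})^n)$. This preserves \eqref{diag} and (c).

Let $\Xi=\sum\iota_l\xi_l$. A symbol $\Xi\sigma'$, with $\sigma'$ satisfying (c), gives the term
\begin{equation}\label{flux}
-iQ\,\partial_x\cT_{\sigma'}=\partial_x(-iQ\cT_{\sigma'})+iQ_x\cT_{\sigma'} .
\end{equation}
This has the required form, because the last term is negligible by Step 2.

\medskip\noindent\textbf{Step 4: $n\ge3$.} A smooth symbol multiplied by $\xi_l-\xi_1$ gives a negligible term. Indeed, write the smooth symbol as a superposition of translations. The factor $\xi_l-\xi_1$ turns the first and the $l$-th copies of $\zeta$ into one of the two bilinear expressions of Lemma \ref{L3}(i), or into its conjugate. The other factors include a band and at least $2k-1$ blocks, so Lemma \ref{L3}(ii) applies to them.

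Modulo such symbols, $\sigma(\xi)$ equals $\sigma(\xi_1,\dots,\xi_1)$, by Taylor's formula. If $d=0$, this vanishes by \eqref{diag}. If $d\ne0$, we use $\Xi=d\xi_1+\sum\iota_l(\xi_l-\xi_1)$. Modulo the same symbols, $\sigma$ then equals $\Xi\sigma'$ with $\sigma'=\sigma(\xi_1,\dots,\xi_1)/(d\xi_1)$, and \eqref{flux} applies.

\medskip\noindent\textbf{Step 5: $n=2$.} If $d=0$, then \eqref{diag} gives $\sigma=(\xi_1-\xi_2)\sigma'=\Xi\sigma'$, where $\sigma'$ satisfies (c). Again \eqref{flux} applies.

Let $d=2$; the case $d=-2$ follows by conjugation. Put $\sigma'=\sigma/(\omega(\xi_1)+\omega(\xi_2))$. We have $i\zeta_t=\omega(D)\zeta+\Pi f(u)$, where $\Pi=\beta(D)(P_{\le K}-P_{\le\kappa})$. Therefore
\begin{equation}\label{nf}
Q\cT_\sigma=\partial_t(iQ\cT_{\sigma'})-iQ_t\cT_{\sigma'}+Q\,\cL(\zeta,\Pi f(u)).
\end{equation}
The first term contributes to $R$. We show that the other two are negligible, using that $Q$ has degree at least $2k$.

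For \eqref{B}, $\partial_ta_0=\partial_xb_0$. For the other equations, $\partial_ta_0$ is a multiple of a derivative of $\partial_xa_0$, plus a term $\Pi'f(u)$, where $\Pi'$ has a smooth symbol supported in $|\xi|\le2\kappa$. The linear parts of $\partial_ta_0$ are covered by Step 2.

In the remaining terms we replace $f(u)$ by $f(u_{\le\Lambda})$, with $\Lambda=2C_0K$. The error is negligible by Lemma \ref{L3}(iii), because $\zeta=\cL(g_{2K})$. The term coming from $Q_t$ now contains two copies of $\zeta$ and at least $(2k-1)+p$ blocks. It is negligible by two applications of Lemma \ref{L3}(ii). In the last term of \eqref{nf}, the same lemma gives $\bil Q\zeta\lesssim\cB$. Finally, $\Pi$ annihilates $f(u_{\le c_0\kappa})$. So every term of $\Pi f(u_{\le\Lambda})$ contains a band, and $\|\Pi f(u_{\le\Lambda})\|_2\lesssim\cB$.
\fim

\begin{prop}\label{P5}
At unit scale,
\begin{align}
\partial_t(e_1-R')+\partial_x(j_1-\Phi')&=S',\label{E2}\\
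\partial_t(\rho_\varphi-R)+\partial_x(\rho_{\varphi\Omega}-\Phi)&=S,\label{M2}
\end{align}
where $R$, $R'$, $\Phi$ are quadratic remainders, $\Phi'$ is a remainder, and $\|S\|_1+\|S'\|_1\lesssim\cB^2$. The bounds for $R$, $\Phi$ and $S$ are proportional to a fixed $C^r$ norm of $\varphi$.
\end{prop}

\pf On the right hand sides of \eqref{EL} and \eqref{ML}, replace $f(u)$ by $f(u_{\le K})$. The errors are $O(\cB^2)$ in $L^1$, by Lemma \ref{L3}(iii) with $\lambda=1$ and $\lambda=4$ respectively. Here we use that $|f(a)|\lesssim|g_1|$.

After this replacement, $\cC$ becomes $P_{\le1}f(u_{\le K})-f(P_{\le1}u_{\le K})$. Its symbol vanishes when all its $p$ input frequencies are at most $1/p$ in modulus. Substitute
\[
u_{\le K}=a_0+\pi\zeta,\qquad a=P_{\le1}u_{\le K},\qquad b=b_0-P_{\le1}\sgn(D)\ell(D)(\zeta-\pi\zeta),
\]
the last formula being for \eqref{B}. This shows that the right hand side of \eqref{EL} is now a remainder. In \eqref{ML} we may replace $z$ by $\zeta$, and $f(a_0)$ has no spectrum in $J$. So the right hand side of \eqref{ML} is now a quadratic remainder.

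We check that both vanish on plane waves. After a translation, preceded for \eqref{NLS} by a phase rotation, we may assume that $a_0$ and $A$ are real. Trigonometric polynomials $\sum c_ne^{in\xi x}$ with real coefficients form an algebra. It is preserved by conjugation and by multipliers with real symbols, so it contains $a$, $b$, $f(a)$, $f(u_{\le K})$ and $\cC$.

For \eqref{B} and \eqref{KdV}, each term of $\Sigma$ contains an odd number of derivatives. Its mean is therefore purely imaginary, and it vanishes because $\Sigma$ is real. For \eqref{NLS}, $\Sigma$ is the imaginary part of a function with real mean. In \eqref{ML} the mean is
\[
-i\varphi(\xi,\xi)\beta(\xi)(f_1\bar A-A\bar f_1),
\]
where $f_1$ is the coefficient of $e^{ix\xi}$ in $f(u_{\le K})$. This vanishes because $f_1$ and $A$ are real.

We can now apply Lemma \ref{L5}. Every operation in its proof is linear in the symbols and uses finitely many of their derivatives, which gives the dependence on $\varphi$.
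\fim

Let $\chi^\pm$ be the parts of $\chi(\xi)-\chi(2\xi)$ supported in $\pm\xi>0$, and let $z_\mu^\pm=\chi^\pm(D/\mu)z$. Integrate \eqref{E2}, and integrate \eqref{M2} with $\varphi=\chi^\pm(\xi)\chi^\pm(\xi')$. By \eqref{quad} and scaling, for all $\lambda\ge C_1\lambda_0$ and $t\in[0,T]$,
\begin{align}
|E_\lambda(t)-E_\lambda(0)|&\lesssim\lambda^{2(1-s_k)}\left(\cM_\lambda^2+\cB_\lambda^2\right),\label{ACE}\\
M_\lambda&\le\lambda^{s_k}\|z_\lambda(0)\|_{L^2}+C\big(\eps^{\theta/2}\cM_\lambda+\cB_\lambda\big).\label{ACM}
\end{align}

\section{Long time bilinear estimates}

We now use the identities of Proposition \ref{P5} to estimate $B_\lambda$ itself.

\begin{prop}\label{P6}
If $C_0$ is large enough in terms of $k$, then
\begin{equation}\label{BB}
B_\lambda\lesssim\eps^{\theta/2}(\cM_\lambda+\cB_\lambda)\qquad\text{for all }\lambda\ge C_1\lambda_0 .
\end{equation}
\end{prop}

The tool is the following elementary inequality. Suppose that $\partial_t\rho_i+\partial_xq_i=S_i$ for $i=1,2$, where all the functions are smooth and integrable in $x$. Then
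\[
\frac d{dt}\int_{x>y}\rho_1(x)\rho_2(y)=\int(q_1\rho_2-\rho_1q_2)\,dx+\int_{x>y}\big(S_1(x)\rho_2(y)+\rho_1(x)S_2(y)\big).
\]
With $n_i=\|\rho_i\|_{L^\infty_tL^1_x}$, it follows that
\begin{equation}\label{DC}
\Big|\iint(q_1\rho_2-\rho_1q_2)\Big|\le2n_1n_2+n_1\|S_2\|_1+n_2\|S_1\|_1 .
\end{equation}
The next lemma controls the contribution of the remainders to the left hand side.

\begin{lemm}\label{L6}
Let $\Phi$ be a remainder at unit scale, and let $h\in\R$.
\begin{enumerate}
\item[(i)] If $\mu\ge C_0\kappa$, or if $\Phi$ is quadratic and $\mu$ is fixed, then
\[
\iint|\Phi|\,|\tau_hz_\mu|^2\lesssim\eps^\theta\mu^{1-\alpha-2s_k}\cB^2 .
\]
\item[(ii)] If $\Phi$ is quadratic and $C_1\lambda_0\le\lambda\le1$, then
\[
\iint|\Phi|\,|\tau_hg_\lambda|^2\lesssim\eps^\theta\lambda^{2(1-s_k)}\cB_\lambda^2 .
\]
\end{enumerate}
\end{lemm}

\pf (i) In a monomial without $b_0$, keep one factor $\zeta$ and $p$ other factors $w_i$, and bound the rest in $L^\infty$. Since $p\theta=1$, the arithmetic-geometric mean inequality gives
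\[
|\zeta|\prod_{i=1}^p|w_i|\le\eps^\theta\sum_{i=1}^p|w_i|^{p+1}+\eps^{-1}|\zeta|^{p+1},
\]
and the same holds for translates. As $p+1\ge6$, the monomial is bounded by
\[
\eps^\theta\cL(|a_0|^{p+1})+\eps^{-1}\cL(|\zeta|^6).
\]
In a monomial containing $b_0$, bound one factor $\zeta$ by $O(\eps)$. Since $2(p-1)\ge p+1$, this monomial is bounded by $\eps\,\cL(|g_\kappa|^2+|\zeta|^6)$.

Put $\Gamma=\mu^{1-\alpha-2s_k}$. If $\mu\ge C_0\kappa$, then $\bil{g_\kappa}{z_\mu}^2\lesssim\Gamma\cB^2$. If $\mu$ is fixed, then $\bil{|a_0|^{k+1}}{z_\mu}^2\lesssim\cB^2$ by Lemma \ref{L3}(ii). So it remains to show that
\[
\bil{|\zeta|^3}{z_\mu}^2\lesssim\eps^4\Gamma\cB^2 .
\]
For $\mu\ge2C_0K$ this follows from $\|\zeta\|_\infty\lesssim\eps$ and $\zeta=\cL(g_{2K})$. The other values of $\mu$ are fixed, and for them it follows from H\"older's inequality and the $L^8$ bound of Lemma \ref{L3}(i).

(ii) Let $\lambda'=\kappa/C_0$. For $\lambda_0\le\lambda\le\lambda'$, \eqref{quad} bounds the integral by
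\[
C\eps^\theta\bil{g_\lambda}{\zeta}^2\lesssim\eps^\theta\lambda^{2(1-s_k)}B_\lambda^2 .
\]
If $\lambda'<\lambda\le1$, then $|g_\lambda|^2\lesssim|g_{\lambda'}|^2+\sum_{\lambda'<\nu\le\lambda}\cL(|z_\nu|^2)$. We apply the preceding bound to the first term and (i) to the others, noting that $B_{\lambda'}\le\cB\le\cB_\lambda$.
\fim

\noindent\textbf{Proof of Proposition \ref{P6}. } We normalize $\lambda=1$ and estimate the two parts of $B_1$.

\medskip\noindent\textbf{Case A: $\mu\ge C_0$.} Put $\Gamma=\mu^{1-\alpha-2s_k}$. Normalize $\mu$ to $1$, apply \eqref{M2} with $\varphi=\chi^\pm(\xi)\chi^\pm(\xi')/\Omega(\xi,\xi')$, and undo the scaling. We obtain
\begin{equation}\label{M3}
\partial_t(\rho-R)+\mu^{\alpha-1}\partial_x(|z_\mu^\pm|^2-\Phi)=S,\qquad\rho=\cL(z_\mu,z_\mu),
\end{equation}
where
\[
\|\rho-R\|_{L^\infty_tL^1_x}\lesssim\mu^{-2s_k}\cM^2,\qquad\|S\|_1\lesssim\mu^{-2s_k}\cB^2 .
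\]
The rescaled forms of \eqref{quad} and of Lemma \ref{L6}(ii) are
\begin{equation}\label{RP}
|R|+|\Phi|\le\sum_{\kappa\mu<\nu\le K\mu}\cL(|z_\nu|^2),\qquad
\iint(|R|+|\Phi|)\,|\tau_hg_1|^2\lesssim\eps^\theta\Gamma\cB^2 .
\end{equation}
In \eqref{E2} we have $\|e_1-R'\|_{L^\infty_tL^1_x}\lesssim\eps^2$. Also $|j_1|\le\cL(|g_1|^2)$, because $a$ is bounded and $a$, $b$ have bounded spectra.

Apply \eqref{DC} to \eqref{M3} and to the translate of \eqref{E2} by $h$, and divide by $\mu^{\alpha-1}$. The products of $R$ or $\Phi$ with $e_1$ or $j_1$ contribute $O(\eps^\theta\Gamma\cB^2)$, by the second bound in \eqref{RP}. The products containing $R'$ or $\Phi'$ contribute the same amount. This follows from the first bound in \eqref{RP} and Lemma \ref{L6}(i), which applies because $\kappa\mu\ge C_0\kappa$. Since $\cM\lesssim\eps$, we arrive at
\[
\iint|z_\mu^\pm|^2\,\tau_he_1\le\mu^{1-\alpha}\iint|\rho|\,|\tau_hj_1|+C\eps^\theta\Gamma(\cM^2+\cB^2).
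\]
Sum over the two signs and take the supremum in $h$. This gives
\[
\bil{g_1}{z_\mu}^2\le C_*\mu^{1-\alpha}\bil{g_1}{z_\mu}^2+C\eps^\theta\Gamma(\cM^2+\cB^2).
\]
The constant $C_*$ comes only from the bounds $|\rho|\le\cL(|z_\mu|^2)$, $|j_1|\le\cL(|g_1|^2)$ and $|g_1|^2\lesssim e_1$. It therefore depends on $k$, but not on $C_0$, $\kappa$ or $K$. We fix $C_0\ge2C_*$ and absorb the first term on the right. This is the required bound.

\medskip\noindent\textbf{Case B: $1\le\mu\le C_0$.} Fix two signs $\pm$ and $\pm'$, and let $J=\pm[\frac14,4]$, $J'=\pm'[\frac\mu4,4\mu]$. For a smooth function $\Theta$ supported in $J^2\times J'^2$, let $\mathcal Q(\Theta)$ be the space-time integral of
\[
\int\Theta(\xi_1,\xi_1',\xi_2,\xi_2')\,\hat z(\xi_1)\overline{\hat z(\xi_1')}\,\widehat{\tau_hz}(\xi_2)\overline{\widehat{\tau_hz}(\xi_2')}\,e^{ix(\xi_1-\xi_1'+\xi_2-\xi_2')}\,d\xi\,d\xi' .
\]
It depends only on the values of $\Theta$ on the hyperplane $\xi_1-\xi_2'=\xi_1'-\xi_2$. If $\Psi$ is the product of the four Littlewood--Paley symbols involved, then
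\[
\|\partial_x(z_1^\pm\,\overline{\tau_hz_\mu^{\pm'}})\|_2^2=\mathcal Q\big((\xi_1-\xi_2')^2\Psi\big).
\]

Write $\Omega_i=\Omega(\xi_i,\xi_i')$, which is an average of $\omega'$. On the hyperplane,
\[
\Omega_1-\Omega_2=(\xi_1-\xi_2')\,q,\qquad
q=\int_0^1W\big(\xi_1'+r(\xi_1-\xi_1'),\ \xi_2+r(\xi_2'-\xi_2)\big)\,dr,
\]
where $W(\xi,\eta)=\frac{\omega'(\xi)-\omega'(\eta)}{\xi-\eta}$. The function $W$ is smooth and bounded below by a positive constant on $J\times J'$. For equal signs this follows from $\omega''>0$, and for opposite signs from $\xi\omega'>0$. Hence $(\xi_1-\xi_2')\Psi/q$ is smooth and supported in the interior of $J^2\times J'^2$.

Expanding this function in a Fourier series and inserting cutoffs, we write it as $\sum_n\gamma_n\varphi_n(\xi_1,\xi_1')\varphi_n'(\xi_2,\xi_2')$. Here $\sum|\gamma_n|\lesssim1$, and $\varphi_n$, $\varphi'_n$ are supported in $J^2$, $J'^2$ and bounded in the $C^r$ norm of Proposition \ref{P5}. Therefore
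\[
\|\partial_x(z_1^\pm\,\overline{\tau_hz_\mu^{\pm'}})\|_2^2=\sum_n\gamma_n\iint\big(\rho_{\varphi_n\Omega}\,\tau_h\rho_{\varphi_n'}-\rho_{\varphi_n}\,\tau_h\rho_{\varphi_n'\Omega}\big).
\]
For each $n$, apply \eqref{DC} to the identity \eqref{M2} for $\varphi_n$ and to the translate of its rescaled version for $\varphi_n'$. All the densities, fluxes and remainders involved are bounded by sums of $\cL(|z_\nu|^2)$ with $\nu$ fixed. By Lemma \ref{L6}(i), used at the scales $1$ and $\mu$, each product containing a remainder contributes $O(\eps^\theta\cB^2)$. So each integral in the sum is $O(\cM^4+\cM^2\cB^2+\eps^\theta\cB^2)$. Since $\cM\lesssim\eps$, this proves \eqref{BB}.
\fim

\section{Global theory}

We return to $m=1$ for \eqref{B}. Fix $s>s_k$ and $\varrho>0$, and put
\[
\delta=s-s_k,\qquad\delta_0=\min\{\delta,1/(2k)\}.
\]
Constants may now depend on $k$, $s$ and $\varrho$. For \eqref{NLS} we write $Z=\|u\|_{L^{2k}([0,T];L^\infty)}$.

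\begin{prop}\label{P7}
There are $\gamma>0$ and $N_0$ with the following property. Let $N\ge N_0$ be dyadic, and let $z$ be a smooth solution with $\|z(0)\|_{H^s}\le\varrho$. If $T\le\exp(\gamma\log^2N)$, then
\begin{equation}\label{main}
\sum_{\lambda\ge N}\lambda^{2\delta}(M_\lambda+B_\lambda)^2\lesssim1,\qquad\sup_{t\in[0,T]}\|z(t)\|_{H^s}\lesssim N^{s+1}.
\end{equation}
For \eqref{NLS}, the condition on $T$ may be replaced by $Z\le\exp(\gamma\log^2N)$.
\end{prop}

\pf Let $\eps=N^{-\delta_0/2}$, let $\lambda_0\sim N^{1-\delta_0/4}$ be dyadic, and put $\lambda_1=C_1\lambda_0$. Since $s_k+\delta_0<\frac12-\frac1{p+1}$, Bernstein's inequality gives
\begin{equation}\label{E0}
\lambda^{-2(1-s_k)}E_\lambda(0)\lesssim\lambda^{-2\delta_0}+\lambda^{-(p+1)\delta_0}\lesssim\lambda^{-2\delta_0},\qquad\lambda\ge1 .
\end{equation}
For $\lambda\ge\lambda_0$ this is $O(N^{-3\delta_0/2})$, which is less than $\eps^2/2$ for large $N$. The function $\sup_{\lambda\ge\lambda_0}\lambda^{-2(1-s_k)}E_\lambda(t)$ is continuous in $t$, and the assumptions are inherited by shorter intervals. By a continuity argument we may thus assume \eqref{H}, provided that we recover it with $\eps^2/2$ in place of $\eps^2$.

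\medskip\noindent\textbf{Step 1: the lowest frequencies.} Let $X$ be $T$ or $Z$, according to the assumption made. We claim that
\begin{equation}\label{base}
B_\lambda\lesssim B_{\lambda_1}+\Theta\qquad(\lambda_0\le\lambda<\lambda_1),\qquad\Theta=N^C(1+X)^C .
\end{equation}
The terms of $B_\lambda$ with $\mu\ge C_0\lambda_1$ are $O(B_{\lambda_1})$ by \eqref{mono}. In the other terms $\mu\sim\lambda\lesssim N$. By \eqref{H}, \eqref{fix} and H\"older's inequality, they are $O((N^\alpha T)^{1/2})$. This proves \eqref{base} for $X=T$.

For $X=Z$ we use the estimate of Ozawa and Tsutsumi \cite{OT},
\[
\big\||D|^{1/2}\big(e^{it\partial_x^2}w\ \overline{e^{it\partial_x^2}w'}\big)\big\|_{L^2(\R^2)}\lesssim\|w\|_{L^2}\|w'\|_{L^2}.
\]
Conservation of mass gives $\|f(u)\|_{L^1_tL^2_x}\lesssim Z^{2k}$. By Duhamel's formula, $\partial_x(z_\lambda\overline{\tau_hz_\mu})$ is then $O(\Theta)$ in $L^2$. So is $\partial_xu_{\le\lambda}\,\overline{\tau_hz_\mu}$ when $\mu\ge C_0\lambda$, because its spectrum lies in $|\xi|\ge\mu/4$. The remaining component $|u_{\le\lambda}|^{k+1}$ of $g_\lambda$ is $O(N^{1/2}Z^k)$ in $L^2_tL^\infty_x$, while $z_\mu$ is bounded in $L^\infty_tL^2_x$. This proves \eqref{base}.

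\medskip\noindent\textbf{Step 2: induction on the frequency.} Let $Y_\lambda=M_\lambda+\eps^{-\theta/4}B_\lambda$. For $\lambda\ge\lambda_1$, \eqref{ACM} and \eqref{BB} give
\[
Y_\lambda\le\lambda^{s_k}\|z_\lambda(0)\|_{L^2}+C\eps^{\theta/4}\sum_{\nu\ge\lambda/C_1}Y_\nu .
\]
Frequencies $\nu<\lambda_1$ occur only if $\lambda<C_1\lambda_1$, and then $Y_{\lambda_1}$ is part of the sum. Using \eqref{base} and $M_\nu\lesssim1$ for these frequencies, we obtain
\begin{equation}\label{rec}
Y_\lambda\le r_\lambda+C\eps^{\theta/4}\sum_{\nu\ge\max\{\lambda_1,\lambda/C_1\}}Y_\nu,\qquad
r_\lambda=\lambda^{s_k}\|z_\lambda(0)\|_{L^2}+C\Theta\,\mathbf 1_{\{\lambda<C_1\lambda_1\}} .
\end{equation}

Define $A$ by $C_1^A=\eps^{-\theta/8}$. Then $A$ is a positive multiple of $\log N$, and $A\ge\delta+1$ for large $N$. Consider the frequency envelope
\[
w_\lambda=\sum_{\nu\ge\lambda_1}\min\big\{(\nu/\lambda)^A,(\nu/\lambda)^{\delta_0/2}\big\}\,r_\nu .
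\]
It satisfies $w_\lambda\ge r_\lambda$ for $\lambda\ge\lambda_1$, and $2^{\delta_0/2}w_{2\lambda}\le w_\lambda\le2^Aw_{2\lambda}$. Hence
\[
\sum_{\nu\ge\lambda/C_1}w_\nu\lesssim w_{\lambda/C_1}\le C_1^Aw_\lambda=\eps^{-\theta/8}w_\lambda .
\]
The number $y=\sup_{\lambda\ge\lambda_1}Y_\lambda/w_\lambda$ is finite, since $Y_\lambda$ decays rapidly and $w_\lambda\gtrsim\lambda^{-A}$. By \eqref{rec}, $y\le1+C\eps^{\theta/8}y$. Thus $Y_\lambda\le2w_\lambda$ when $N$ is large.

Now let $\lambda\ge N$. For large $N$ we have $C_1\lambda_1\le N^{1-\delta_0/8}$, so the part of $w_\lambda$ containing $\Theta$ is at most
\[
C\Theta N^{-A\delta_0/8}(N/\lambda)^A .
\]
Here $N^{-A\delta_0/8}=\exp(-c\log^2N)$ for some $c>0$. If $\gamma$ is small and $N$ is large, this part is therefore at most $\lambda^{-\delta-1}$. The other part, multiplied by $\lambda^\delta$, equals
\[
\sum_{\nu\ge\lambda_1}\min\big\{(\nu/\lambda)^{A-\delta},(\lambda/\nu)^{\delta-\delta_0/2}\big\}\,\nu^s\|z_\nu(0)\|_{L^2}.
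\]
By Young's inequality its $\ell^2$ norm is $O(\varrho)$. This proves the first bound in \eqref{main}.

\medskip\noindent\textbf{Step 3: recovering \eqref{H}.} For $\lambda\ge C_1N$, Step 2 gives $\cM_\lambda+\cB_\lambda\lesssim\lambda^{-\delta}$. By \eqref{ACE} and \eqref{E0},
\[
\lambda^{-2(1-s_k)}E_\lambda(t)\lesssim N^{-2\delta_0}.
\]
For $\lambda_0\le\lambda<C_1N$, \eqref{mono} gives $E_\lambda\lesssim E_{C_1N}$, and so
\[
\lambda^{-2(1-s_k)}E_\lambda(t)\lesssim N^{-2\delta_0}(N/\lambda_0)^2\lesssim N^{-3\delta_0/2}.
\]
For large $N$, both bounds are less than $\eps^2/2=N^{-\delta_0}/2$. This closes the continuity argument.

Finally, the first bound in \eqref{main} controls $\|z-z_{\le N}\|_{H^s}$. For \eqref{B} we have $\|z_{\le N}\|_{L^2}^2\lesssim E_N\le N^2$, and for the other equations the $L^2$ norm is conserved. Hence $\|z_{\le N}\|_{H^s}\lesssim N^{s+1}$.
\fim

\noindent\textbf{Proof of Theorem \ref{T1}. } Given $T$, let $N\ge N_0$ be the least dyadic number with $2+T\le\exp(\gamma\log^2N)$. For smooth solutions, \eqref{main} is the bound \eqref{pb}.

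For general data, approximate $z(0)$ by $P_{\le2^n}z(0)$. By Proposition \ref{P4}, the corresponding smooth solutions converge to $z$ in $H^s$ on each compact subinterval of its lifespan. So $z$ satisfies \eqref{pb} as long as it exists. Since the local existence time depends only on the $H^s$ norm, the solution is global. Uniqueness and continuous dependence on $[0,T]$ follow by iterating Proposition \ref{P4}.
\fim

\noindent\textbf{Proof of Theorem \ref{T3}. } Global well-posedness follows in the same way, and negative times are covered by time reversal. To prove scattering for \eqref{NLS}, we bound $Z$ independently of $T$ for smooth solutions with $\|u(0)\|_{H^s}\le\varrho$.

Suppose that $Z\le\exp(\gamma\log^2N)$, so that \eqref{main} holds. The norm of $L^{2k}_tL^\infty_x$ is scale invariant, and $2k\ge6$. Hence \eqref{GN} and Bernstein's inequality give, for $\lambda\ge N$,
\[
\|u_\lambda\|_{L^{2k}_tL^\infty_x}^{2k}\lesssim M_\lambda^{2k-4}B_\lambda^2\lesssim\lambda^{-(2k-2)\delta}.
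\]
Thus $u-u_{\le N}$ is $O(1)$ in $L^{2k}_tL^\infty_x$. By conservation of mass,
\[
\|u-u_{\le N}\|_{p+1}\lesssim1,\qquad\|u\|_{p+1}^{p+1}\lesssim Z^{2k}.
\]

Let $a=u_{\le N/c_0}$, and let $\cC$ be the corresponding commutator. It has spectrum in $|\xi|\lesssim N$, and it vanishes if $u$ is replaced by $u_{\le N}$. Therefore $\|\cC\|_{(p+1)/p}\lesssim\|u\|_{p+1}^{p-1}$, and
\[
\|a\,\cC\|_1+N^{-1}\big(\|a_x\cC\|_1+\|a\,\cC_x\|_1\big)\lesssim Z^{2kp/(p+1)}.
\]
The densities $\rho=|a|^2$ and $\mathsf p=2\im(\bar aa_x)$ satisfy
\begin{align*}
\rho_t+\mathsf p_x&=2\im(\bar a\,\cC),\\
\mathsf p_t+\partial_x\Big(4|a_x|^2-\rho_{xx}+\tfrac{2k}{k+1}\rho^{k+1}\Big)&=2\re(\bar\cC a_x-\bar a\,\cC_x).
\end{align*}
Since $\mathsf p^2\le4\rho|a_x|^2$, inequality \eqref{DC} yields the interaction Morawetz estimate of \cite{PV,CGT} with an error term:
\[
\|\rho_x\|_2^2\lesssim N\big(1+Z^{2kp/(p+1)}\big).
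\]
We combine this with \eqref{GN}, with $\|a\|_\infty\lesssim N^{1/2}$, and with $\|u-a\|_{L^{2k}_tL^\infty_x}\lesssim1$. The result is
\[
Z^{2k}\lesssim N^{k-2}\big(1+Z^{2kp/(p+1)}\big),
\]
and so $Z\le CN^p$.

Fix $N\ge N_0$ so large that $CN^p<\exp(\gamma\log^2N)$. By continuity in $T$, the bound $Z\le CN^p$ then holds for all $T$, and so does \eqref{main}. The bounds for $Z$ and for the $H^s$ norm pass to $H^s$ solutions by approximation. By \eqref{tame}, $f(u)\in L^1([0,\infty);H^s)$. Duhamel's formula now shows that $e^{-it\partial_x^2}u(t)$ converges in $H^s$.
\fim

\end{document}
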